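\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\TV}{TV}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\begin{center}
{\bf\Large Estimating the Optimal Risk Is Nearly as Hard as Learning, with Application to Noisy Combinatorial Optimization}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
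\end{center}

\begin{abstract}
In linear regression, the risk of the best predictor can be estimated from about the square root of the number of observations needed to learn it. We ask whether any class of binary classifiers allows a similar saving when the covariate distribution is known and the labels are arbitrary, and we show that none does. For every class, every covariate distribution and every sample size $n$, the minimax error of estimating the optimal risk is at least the minimax excess risk of learning, divided by $\exp\{C(\log n\log\log n)^{1/2}\}$ with a universal constant $C$. Both rates are determined by the local metric entropy up to this factor. The proof is a moment-matching argument that needs no product structure. It uses a prior that maximizes entropy minus twice a mutual information, which forces a Poincar\'e inequality and yields a cumulant expansion with a controlled remainder. As an application, we show that the plug-in estimator of the optimal value of any zero-one linear program with Gaussian noise in its weights is minimax optimal up to a subpolynomial factor.
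\end{abstract}

\section{Introduction}\label{sc_intro}

Before paying for enough labels to train a classifier, one would like to know how well the best classifier in a given class would perform. Only a single number is sought, so this task might need far fewer labels than training does. When such a saving is possible has been a central question of property testing since \citet{GGR1998} and \citet{KearnsRon2000}. The numerical version considered here is known in that literature as distance approximation, or tolerant testing \citep{Parnas2006}.

Large savings are known in several models with a known covariate distribution. Under the $d$-dimensional Gaussian distribution, $O\{(d\log d)^{1/2}\}$ labels suffice to test whether the data are linearly separable, whereas learning needs order $d$ \citep{Balcan2012}. In linear regression with known covariance, the optimal risk can be estimated from $O(d^{1/2})$ observations \citep{Dicker2014,Verzelen2018}. \citet{KongValiant2018} proved that this remains true when the response depends on the covariate in an arbitrary way. They also reached $O(d^{1/2})$ for linear classification, but only under a Gaussian logistic model. They named general model classes and losses as a direction for further work, and suggested that strong guarantees in classification would require restrictive assumptions on the data and labels.

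The known obstructions are of three kinds. First, when the covariate distribution is unknown, one can place it on a shattered set and appeal to lower bounds for support size estimation \citep{Valiant2011,WuYang2019}. This is the route of \citet{Blais2021}; see also \citet{Chen2026} for a tight bound for halfspaces. It is not available once the distribution is fixed. Second, moment matching gives sharp bounds for functionals that are sums over coordinates \citep{Lepski1999,CaiLow2011}, and near-sharp bounds for distances defined by smoothness classes \citep{Liang2019}. These arguments use independent priors on the coordinates, and a general class offers no such coordinates. Third, \citet{KothariLivni2018} convert any procedure that distinguishes structured labels from random ones into a learner. Their reduction applies to every class and distribution, but it enlarges the sample polynomially, which leaves room for savings like those above.

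This leaves the following question: is there a class of classifiers and a covariate distribution for which the optimal risk can be estimated at a polynomially faster rate than the class can be learned? We answer it in the negative. The results are these.
\begin{itemize}
\item For every class and every known covariate distribution, we determine the minimax error of estimating the optimal risk up to a factor $n^{o(1)}$, and show that it agrees with the minimax excess risk of learning. In terms of sample size, for each integer $K$, if $n$ labels estimate the optimal risk to within a small enough multiple of $\alpha$, then about $n^{1+1/K}$ labels learn the class to within $O(\alpha)$.

\item We construct pairs of indistinguishable priors from an arbitrary packing of the class. The construction replaces independence across coordinates by a Poincar\'e inequality, which we obtain from a variational principle.

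\item We apply the construction to combinatorial optimization with noisy weights. For every feasible set in $\{0,1\}^d$, no estimator of the optimal value improves on the worst-case error of the plug-in estimator by more than a factor $d^{o(1)}$.
\end{itemize}
A known covariate distribution is the limit of semi-supervised learning with an unlimited unlabeled sample. Our lower bounds therefore hold for any amount of unlabeled data.

Section~\ref{sc_MM} sets out the model and describes the priors. Section~\ref{sc_theo} states the results for classification, and Section~\ref{sc_app} treats zero-one programs. Section~\ref{sc_dis} lists what remains open. All proofs are in the Supplementary Material appended below.

\section{Model and Methodology}\label{sc_MM}

\subsection{Model and Data}

Let $P$ be a known probability measure on a measurable space $\cX$, and let $\cC$ be a nonempty class of measurable functions $f:\cX\to\{-1,1\}$. We take $\cC$ to be countable to avoid questions of measurability; a class that is separable in $L^1(P)$ may be replaced by a countable dense subclass. Write $\rho(f,g)=P(f\neq g)$.

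We observe $n$ independent copies of $(X,Y)$, where $X\sim P$ and $Y\in\{-1,1\}$. The regression function $\eta(x)=E(Y\mid X=x)$ is an unknown measurable function with values in $[-1,1]$. The risk of $f$ and the optimal risk in the class are
\[
R_\eta(f)=\Pr\{Y\neq f(X)\}=\frac12\Big(1-\int\eta f\,dP\Big),\qquad R^*_\eta=\inf_{f\in\cC}R_\eta(f).
\]
We compare the two minimax quantities
\[
V_n=\inf_T\sup_\eta E_\eta|T-R^*_\eta|,\qquad
L_n=\inf_{\hat f}\sup_\eta\big\{E_\eta R_\eta(\hat f)-R^*_\eta\big\}.
\]
Here $T$ is a real-valued statistic and $\hat f$ is a learner with values in $\cC$. Both may depend on $P$ and $\cC$, and no computational restriction is imposed. Training on one half of a sample and validating on the other gives
\begin{equation}\label{eq_split}
V_{2n}\leq L_n+n^{-1/2}.
\end{equation}
Our subject is the reverse inequality. Throughout, logarithms are natural, and $C$ and $c$ denote positive universal constants whose values may change between occurrences.

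\subsection{Local Entropy}

Learnability under a fixed distribution is governed by metric entropy \citep{Benedek1991}. We use a local version, as is customary in minimax theory \citep{YangBarron1999}.

\begin{defi}[Local entropy]
For $0<\varepsilon\leq1$, let $H(\varepsilon)\in[0,\infty]$ be the supremum of $\log|\cG|$ over finite nonempty $\cG\subset\cC$ such that $\varepsilon\leq\rho(f,g)\leq4\varepsilon$ for all distinct $f,g\in\cG$. Set
\[
\psi_n=n^{-1/2}+\sup_{0<\varepsilon\leq1}\min\big[\varepsilon,\{\varepsilon H(\varepsilon)/n\}^{1/2}\big].
\]
\end{defi}

\subsection{Priors with Matching Power Sums}\label{sc_prior}

We take the regression function to be a weighted sum of $K+1$ random classifiers. The weights move along a curve on which the largest weight changes but the first $K$ power sums do not. Let $\tau_K=(8K^2)^{-K}/4$.

\begin{lemm}\label{le_weights}
For every integer $K\geq1$, there are smooth functions $t_0,\ldots,t_K:[0,\tau_K]\to(0,1)$ such that
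\begin{itemize}
\item[(i)] $\sum_{j=0}^Kt_j=1$, and $\sum_{j=0}^Kt_j^r$ is constant for $r=1,\ldots,K$;
\item[(ii)] $t_0\geq5/8$ and $t_0(\tau_K)-t_0(0)\geq\tau_K$;
\item[(iii)] $\sum_{j=0}^K\int_0^{\tau_K}|t_j'(\tau)|\,d\tau\leq1/4$.
\end{itemize}
\end{lemm}

Given a probability measure $\mu$ on a finite subset of $\cC$ and an amplitude $0<\gamma\leq1/2$, draw $f_0,\ldots,f_K$ independently from $\mu$ and put
\begin{equation}\label{eq_prior}
\eta_\tau=\frac\gamma2\sum_{j=0}^Kt_j(\tau)f_j .
\end{equation}
Since $t_0$ exceeds the sum of the other weights and the $f_j$ take values $\pm1$, the sign of $\eta_\tau$ is $f_0$ everywhere. Hence $f_0$ is an optimal classifier, whatever else $\cC$ contains, and
\begin{equation}\label{eq_value}
R^*_{\eta_\tau}=\frac12-\frac\gamma4+\frac\gamma2\sum_{j=1}^Kt_j(\tau)\rho(f_0,f_j).
\end{equation}
The mean of the optimal risk thus moves with $t_0$. On the other hand, the first $K$ cumulants of $\eta_\tau$ do not depend on $\tau$.

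Equal cumulants do not by themselves make the data indistinguishable. For example, if $\mu$ is a mixture of two components with very different covariances, the data may reveal which of the $f_j$ came from which component. We exclude all such behavior by choosing $\mu$ to maximize
\begin{equation}\label{eq_var}
\Ent(\mu)-2I_\mu(f;W).
\end{equation}
Here $\Ent$ is Shannon entropy, $I_\mu$ is mutual information when $f\sim\mu$, and $W$ is an auxiliary noisy sample from $f$, defined in Section~\ref{sc_base}. The second-order condition at the maximizer bounds the maximal correlation of $f$ and $W$. This gives a Poincar\'e inequality for $W$, and in turn a cumulant expansion whose remainder we can control.

Several ingredients come from earlier work. The link between maximal correlation and the Hessian of an entropy difference is described by \citet{Anantharam2013}. Deriving a Poincar\'e inequality from conservation of variance under a noisy observation is the principle behind localization schemes \citep{ChenEldan2022}. \citet{Courtade2019} obtained Stein kernels from a Poincar\'e inequality, and \citet{Fathi2021} iterated their construction; we use a discrete version of that iteration. Producing equal power sums by shifting the constant term of a polynomial is classical.

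\section{Theoretical Results}\label{sc_theo}

The basic construction starts from a finite set $\cG\subset\cC$ with the following properties.

\paragraph{Assumption A}
\begin{itemize}
\item[(A1)] For some $0<\varepsilon\leq1$, all distinct $f,g\in\cG$ satisfy $\varepsilon\leq\rho(f,g)\leq4\varepsilon$.
\item[(A2)] The number $k=\log|\cG|$ is at least $3$.
\end{itemize}
Assumption A only names a packing. It requires no shattering, symmetry or independence. Let $\mathbb P_\tau$ denote the marginal law of the sample of size $n$ under the prior~\eqref{eq_prior}, and define
\[
\kappa_K=(520K^{5/2})^{-1},\qquad c_K=2^{-17}(6K)^{-2K}.
\]

\begin{prop}\label{pr_main}
Under Assumption A, let $n,K\geq1$ be integers and let
\begin{equation}\label{eq_gamma}
0<\gamma\leq\min\bigg\{\frac12,\ \kappa_K\Big(\frac{k^{K/(K+1)}}{n\varepsilon}\Big)^{1/2}\bigg\}.
\end{equation}
Then there is a probability measure $\mu$ on $\cG$ such that $E\rho(f_0,f_1)\geq\varepsilon/4$ and
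\[
\TV(\mathbb P_0,\mathbb P_{\tau_K})\leq\tau_K/64 .
\]
\end{prop}

Section~\ref{sp_A} of the Supplementary Material contains the proof. Combining the proposition with \eqref{eq_value} gives the main lower bound.

\begin{theo}\label{th_lower}
For every $P$ and $\cC$, all integers $n,K\geq1$, and every $\varepsilon$ with $H(\varepsilon)\geq3$,
\[
V_n\geq c_K\min\bigg\{\varepsilon,\ \Big(\frac{\varepsilon H(\varepsilon)^{K/(K+1)}}{n}\Big)^{1/2}\bigg\}.
\]
Moreover, $V_n\geq n^{-1/2}/16$ always holds.
\end{theo}

We prove Theorem~\ref{th_lower} in Section~\ref{sp_B}. For $K=1$, the bound involves the square root of the entropy, as in testing problems. As $K$ grows, it approaches the learning rate, which involves the entropy itself. The Bayes classifier belongs to $\cC$ under our priors, so the bound also applies to estimating the Bayes risk when the class is correctly specified.

As an illustration, take homogeneous halfspaces under the standard Gaussian distribution on $\mathbb R^d$. Here $\rho$ is the angle between normal vectors divided by $\pi$, so $H(1/4)\geq cd$ for large $d$. For every $\delta>0$ there is then an accuracy, independent of $d$, that requires at least $d^{1-\delta}$ labels for large $d$. The $O(d^{1/2})$ rate of \citet{KongValiant2018} therefore does not extend from the logistic model to arbitrary labels.

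We now compare estimation with learning. For $n\geq16$, write
\[
\Gamma_n=\exp\{C(\log n\log\log n)^{1/2}\},
\]
where $C$ is a sufficiently large universal constant.

\begin{theo}\label{th_equiv}
The following statements hold for every $P$ and $\cC$.
\begin{itemize}
\item[(a)] For $n\geq16$, both $V_n$ and $L_n+n^{-1/2}$ lie between $\psi_n/\Gamma_n$ and $C\psi_n\log n$. In particular, after enlarging the constant in $\Gamma_n$,
\[
V_n\geq L_n/\Gamma_n .
\]
\item[(b)] Let $K\geq1$ be an integer and $0<\alpha\leq1$. If $V_n<c_K\alpha$, then $L_{n'}\leq C\alpha$ for every $n'\geq2n^{1+1/K}\log^2(e/\alpha)$.
\end{itemize}
\end{theo}

The proof is in Section~\ref{sp_C}. Since the constants are universal, the class and the distribution may vary with $n$, so the theorem covers high-dimensional as well as nonparametric problems. Allowing the learner to output classifiers outside $\cC$ can only decrease $L_n$, so the conclusion $V_n\geq L_n/\Gamma_n$ covers such learners too.

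The exponent $1+1/K$ in part (b) cannot be replaced by $1$ while keeping a fixed ratio between the two accuracies. To see this, let $\cC$ contain all sign functions on $d$ equally likely points, so that $R_\eta^*=(1-\int|\eta|\,dP)/2$. The function $|u|$ is within $C/K$ of a polynomial of degree $K$ on $[-1,1]$. For $r\leq K$, the $U$-statistic with kernel $d^{r-1}Y_1\cdots Y_r1\{X_1=\cdots=X_r\}$ is unbiased for $\int\eta^r\,dP$ and has variance $O_K(n^{-1}+d^{K-1}n^{-K})$. Hence $O_K(d^{1-1/K})$ labels give accuracy $C/K$, whereas learning needs order $d$. This is the usual polynomial approximation estimator \citep{CaiLow2011,Tian2017}.

Theorem~\ref{th_equiv} turns entropy estimates into minimax exponents. Let $M(\varepsilon)$ be the largest cardinality of a subset of $\cC$ whose pairwise distances are at least $\varepsilon$.

\begin{coro}\label{co_entropy}
If $\log M(\varepsilon)=\varepsilon^{-a+o(1)}$ as $\varepsilon\to0$ for some $a>0$, then
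\[
V_n=n^{-1/\max(2,\,1+a)+o(1)}.
\]
\end{coro}

For example, convex subsets of $[0,1]^d$ under the uniform distribution have $a=(d-1)/2$ for $d\geq2$ \citep{Dudley1999}. The risk of the best convex decision region can thus be estimated at the rate $n^{-\min\{1/2,\,2/(d+1)\}+o(1)}$ and no faster.

In property testing, the label is usually a deterministic function of the covariate, and $R^*_\eta$ is then the distance from that function to $\cC$. Our results carry over to this setting under two conditions.

\paragraph{Assumption B}
\begin{itemize}
\item[(B1)] The measure $P$ has no atoms.
\item[(B2)] The class $\cC$ is totally bounded in $\rho$.
\end{itemize}
Neither condition can be dropped, because the distance to $\cC$ is always zero when $\cC$ is dense among all sign functions.

\begin{coro}\label{co_det}
Under Assumption B, $V_n$ is unchanged if the supremum in its definition is restricted to $\eta$ with values in $\{-1,1\}$.
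\end{coro}

Both corollaries are proved in Section~\ref{sp_C}.

\section{Application to Combinatorial Optimization}\label{sc_app}

\subsection{Zero-one Programs with Noisy Weights}

Let $\cF\subset\{0,1\}^d$ be nonempty, and let $v(\theta)=\max_{x\in\cF}\theta\cdot x$ for $\theta\in\mathbb R^d$. The set $\cF$ may encode the paths between two vertices of a graph, or its matchings, tours or cuts. Minimization is covered by changing the sign of $\theta$. We observe
\[
U=\theta+Z,\qquad Z\sim N(0,I_d),
\]
and wish to estimate $v(\theta)$. Other noise levels follow by scaling.

The plug-in estimator $v(U)$ is optimistic, because the optimizer favors coordinates with large noise and these errors add up along the selected solution. This effect is called the optimizer's curse \citep{Smith2006}. \citet{Gupta2021} and \citet{Iyengar2023} correct the in-sample value so that it estimates the true performance of the selected decision. We ask whether a correction can recover the optimal value itself. Define
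\[
V(\cF)=\inf_T\sup_{\theta\in\mathbb R^d}E|T(U)-v(\theta)|,\qquad
w(\cF)=E\max_{x\in\cF}|Z\cdot x|.
\]
The error of the plug-in estimator is at most $w(\cF)$ for every $\theta$.

\subsection{Minimax Error}

\begin{theo}\label{th_prog}
For every $d\geq16$ and every nonempty $\cF\subset\{0,1\}^d$,
\[
w(\cF)/\Gamma_d\leq V(\cF)\leq w(\cF).
\]
\end{theo}

Section~\ref{sp_D} derives Theorem~\ref{th_prog} from Proposition~\ref{pr_main}. For $\cF=\{0,1\}^d$ the functional is essentially the $\ell_1$ norm, and sharper results are known \citep{CaiLow2011}. The point of the theorem is that the feasible set is arbitrary. For instance, in any directed acyclic graph, the minimax error of estimating a shortest-path length is, up to $d^{o(1)}$, the expected largest absolute noise total along a path between the two endpoints.

The zero-one structure is essential. If $\cF$ is replaced by the Euclidean unit ball, then $v(\theta)=\|\theta\|_2$ can be estimated with error $O(d^{1/4})$ \citep{Collier2017}, although $w(\cF)$ is of order $d^{1/2}$. In that case the optimizer moves with every perturbation of $\theta$, whereas in~\eqref{eq_prior} it stays at $f_0$. The same contrast separates linear regression from classification.

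\section{Discussion}\label{sc_dis}

We have shown that estimating the optimal risk and learning have the same minimax rate, up to a subpolynomial factor and the parametric term $n^{-1/2}$, for every class of binary classifiers and every known covariate distribution. The polynomial savings in rate known for least squares, for logistic labels and for testing exact membership have no counterpart in agnostic classification.

We have not determined the exact size of the remaining factor, and do not know whether $\Gamma_n$ can be replaced by a power of $\log n$. Relatedly, for a class with entropy $k$ at a constant scale and a small fixed accuracy $\alpha$, Theorem~\ref{th_lower} gives a sample size exponent of $1-O\{\log\log(1/\alpha)/\log(1/\alpha)\}$ in $k$, while the example after Theorem~\ref{th_equiv} attains $1-c\alpha$. Our results also concern randomly sampled labels only. If the statistician chooses which points to label, much larger savings are possible for some classes \citep{BlumHu2018}, and it would be interesting to characterize those classes.

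\newpage
\appendix
\begin{center}
{\bf\Large Supplementary Material}
\end{center}

\section{Proofs of Lemma~\ref{le_weights} and Proposition~\ref{pr_main}}\label{sp_A}

\subsection{The Weights}

\begin{proof}[Proof of Lemma~\ref{le_weights}]
Put $h=1/(4K^2)$ and $z_0=1-hK(K+1)/2\geq3/4$, and let
\[
q(z)=(z-z_0)\prod_{j=1}^K(z-jh).
\]
The points $(i+1/2)h$, $i=0,\ldots,K$, are at most $3/8$. At these points $q$ alternates in sign, and $|q|\geq(3/8)(h/2)^K>\tau_K$. For $0\leq\tau\leq\tau_K$, the polynomial $q-\tau$ therefore has a root $t_j(\tau)$ in the interval $((j-1/2)h,(j+1/2)h)$ for each $j=1,\ldots,K$. These $K$ roots sum to at most $1/4+Kh/2\leq3/8$.

Changing the constant term leaves the first $K$ elementary symmetric functions of the $K+1$ roots unchanged. By Newton's identities, it also leaves the first $K$ power sums unchanged. In particular, the roots sum to $1$, so the remaining root $t_0(\tau)$ is real and at least $5/8$. This proves (i) and the first part of (ii).

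All roots are simple, so they are smooth in $\tau$, and $t_j'=1/q'(t_j)$ has constant sign. We have $t_0'=1/\prod_{j\geq1}(t_0-t_j)\geq1$, which completes (ii). Each $t_j$ with $j\geq1$ is monotone and moves by at most $h/2$, so the monotone function $t_0$ moves by at most $Kh/2$. The total is at most $Kh\leq1/4$, which is (iii).
\end{proof}

\subsection{Reduction to Poisson Vectors}

Partition $\cX$ into the finitely many cells on which all members of $\cG$ are constant, and discard the null cells. Every $\eta_\tau$ is constant on each cell, so the cells of the $X_i$ and the labels form a sufficient statistic. For Proposition~\ref{pr_main} we may thus assume that $\cX$ is finite and that $P(x)>0$ for all $x$.

Let $\Omega=\cX\times\{-1,1\}$, with elements $\omega=(x,y)$, and let $Q(\omega)=P(x)/2$. One labeled observation has law $\{1+y\eta(x)\}Q(\omega)$. For a function $F$ on $\mathbb N_0^\Omega$, define
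\[
D_\omega F(u)=F(u+e_\omega)-F(u),
\]
where $e_\omega$ is the coordinate vector. Let $\cH_r=L^2(\Omega^r,Q^{\otimes r})$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. If $F$ is real-valued, we regard $D^rF(u)=(D_{\omega_1}\cdots D_{\omega_r}F(u))$ as an element of $\cH_r$. If $F$ takes values in $\cH_r$, then $DF$ takes values in $\cH_{r+1}$.

Let $N$ have independent Poisson coordinates with means $\lambda(\omega)>0$; we call $\lambda$ its intensity. For bounded real $F$ and $r\geq1$, we use
\begin{align}
\Var F(N)&\leq\sum_\omega\lambda(\omega)E\{D_\omega F(N)\}^2,\label{eq_P1}\\
\sum_{\omega_1,\ldots,\omega_r}\prod_{i=1}^r\lambda(\omega_i)\,\{ED_{\omega_1}\cdots D_{\omega_r}F(N)\}^2&\leq r!\,\Var F(N),\label{eq_P2}\\
\frac{\partial}{\partial\lambda(\omega)}EF(N)&=ED_\omega F(N).\label{eq_P3}
\end{align}
The first is the Poisson Poincar\'e inequality. The second holds because the left side divided by $r!$, summed over $r\geq1$, equals $\Var F(N)$. See \citet{LastPenrose2011} for both. The third follows by differentiating the Poisson probabilities.

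\subsection{The Base Measure}\label{sc_base}

Set
\begin{equation}\label{eq_ms}
m=\frac{k}{44\gamma^2\varepsilon},\qquad s=\frac nm .
\end{equation}
Since $44\cdot6144\leq520^2$, condition~\eqref{eq_gamma} implies
\begin{equation}\label{eq_s}
s\leq\frac{k^{-1/(K+1)}}{6144K^5}<1 .
\end{equation}
Given $f\in\cG$, let $W$ be a Poisson vector with intensity $m\{1+\gamma yf(x)\}Q(\omega)$. The functional~\eqref{eq_var} is continuous on the simplex of probability measures on $\cG$. Let $\mu$ be a maximizer. From now on $f\sim\mu$, and $\nu$ denotes the marginal law of $W$.

\begin{lemm}\label{le_base}
If $f,f'$ are independent with law $\mu$, then $E\rho(f,f')\geq\varepsilon/4$. Moreover, for every bounded $F:\mathbb N_0^\Omega\to\mathbb R$,
\begin{equation}\label{eq_poincare}
\Var F(W)\leq3m\,E\|DF(W)\|^2 .
\end{equation}
\end{lemm}

\begin{proof}
For $f,g\in\cG$, the Kullback--Leibler divergence between the corresponding laws of $W$ is
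\[
m\rho(f,g)\,\gamma\log\frac{1+\gamma}{1-\gamma}\leq4m\varepsilon\cdot\frac{2\gamma^2}{1-\gamma^2}\leq\frac{32}{3}m\gamma^2\varepsilon\leq\frac k4 .
\]
The mutual information is therefore at most $k/4$ under every prior. The uniform prior gives \eqref{eq_var} a value of at least $k/2$, so $\Ent(\mu)\geq k/2$. If $p_*$ is the largest mass of $\mu$, then $\Ent(\mu)\leq\log2+(1-p_*)k$. Since $k\geq3$, this gives $1-p_*\geq1/4$. Hence
\[
E\rho(f,f')\geq\varepsilon\Pr(f\neq f')\geq\varepsilon(1-p_*)\geq\varepsilon/4 .
\]

Next, let $\phi$ be a function on the support of $\mu$ with $E\phi(f)=0$, and put $\hat\phi(W)=E\{\phi(f)\mid W\}$. Both functions are bounded. For small $|\delta|$, the prior $(1+\delta\phi)\mu$ gives $W$ the law $(1+\delta\hat\phi)\nu$. The mutual information is the entropy of $W$ minus a term that is linear in the prior, and all these entropies are finite. The second derivative of \eqref{eq_var} at $\delta=0$ is thus $-E\phi^2+2E\hat\phi^2$. By maximality,
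\[
E\hat\phi(W)^2\leq\tfrac12E\phi(f)^2 .
\]
Take $\phi(f)=E\{F(W)\mid f\}-EF(W)$. Then
\[
E\phi^2=\Cov\{\hat\phi(W),F(W)\}\leq\big\{\tfrac12E\phi^2\cdot\Var F(W)\big\}^{1/2},
\]
so $E\phi^2\leq\Var F(W)/2$. As $\Var F(W)=E\phi^2+E\Var\{F(W)\mid f\}$, we obtain
\[
\Var F(W)\leq2E\Var\{F(W)\mid f\}.
\]
Finally, apply \eqref{eq_P1} conditionally on $f$, noting that the intensity is at most $3mQ/2$.
\end{proof}

\subsection{Stein Kernels}

Define $g_1:\mathbb N_0^\Omega\to\cH_1$ by $g_1(W)(x,y)=1+\gamma yE\{f(x)\mid W\}$.

\begin{lemm}\label{le_stein}
There are functions $g_r\in L^2(\nu;\cH_r)$, $r\geq2$, such that for every $r\geq1$ and every bounded $F:\mathbb N_0^\Omega\to\cH_r$,
\begin{equation}\label{eq_stein}
E\langle g_r(W),F(W)\rangle=\langle Eg_r(W),EF(W)\rangle+E\langle g_{r+1}(W),DF(W)\rangle,
\end{equation}
and
\begin{equation}\label{eq_gnorm}
E\|g_{r+1}(W)\|^2\leq8\gamma^2\varepsilon(3m)^r .
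\end{equation}
\end{lemm}

\begin{proof}
Suppose that $g_r$ has been constructed, and put $\sigma_r^2=E\|g_r-Eg_r\|^2$. By the Cauchy--Schwarz inequality and \eqref{eq_poincare}, applied to each coordinate of $F$,
\[
|E\langle g_r-Eg_r,F\rangle|\leq\sigma_r(3m)^{1/2}(E\|DF\|^2)^{1/2}.
\]
Thus $DF\mapsto E\langle g_r-Eg_r,F\rangle$ is a well-defined linear functional on a subspace of $L^2(\nu;\cH_{r+1})$, of norm at most $\sigma_r(3m)^{1/2}$. Extend it to the whole space with the same norm, and let $g_{r+1}$ be its Riesz representative. This gives \eqref{eq_stein}, together with $\sigma_{r+1}^2\leq E\|g_{r+1}\|^2\leq3m\sigma_r^2$. By Jensen's inequality and (A1),
\[
\sigma_1^2\leq\gamma^2E\int(f-Ef)^2\,dP=2\gamma^2E\rho(f,f')\leq8\gamma^2\varepsilon .
\]
Now \eqref{eq_gnorm} follows by induction.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Proposition~\ref{pr_main}]
The bound on $E\rho(f_0,f_1)$ is in Lemma~\ref{le_base}. We prove the total variation bound in four steps.

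\emph{Step 1: representation of the data.} Let $(f_j,W_j)$, $j=0,\ldots,K$, be independent copies of $(f,W)$. For $p=(p_0,\ldots,p_K)\in(0,1)^{K+1}$, let $S_j$ be obtained by keeping each point of $W_j$ independently with probability $p_j$. Let $B$ be an independent Poisson vector with intensity $nQ$, and put $S=B+\sum_jS_j$. Given $f_0,\ldots,f_K$, the vector $S$ is Poisson with intensity
\begin{equation}\label{eq_int}
\Big[n+m\sum_{j=0}^Kp_j\{1+\gamma yf_j(x)\}\Big]Q(\omega).
\end{equation}
For $p_j=st_j(\tau)$, this equals $2n\{1+y\eta_\tau(x)\}Q(\omega)$. In that case $S$ is the count vector of a labeled sample with regression function $\eta_\tau$, whose size is Poisson with mean $2n$.

\emph{Step 2: expansion of the derivative.} Fix $T:\mathbb N_0^\Omega\to[0,1]$ and let $\Phi(p)=ET(S)$. Fix $j$, and define
\[
F_r(u)=E\{D^rT(S)\mid W_j=u\}\in\cH_r .
\]
These functions are bounded. A point added to $W_j$ is kept with probability $p_j$, so
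\[
DF_r=p_jF_{r+1}.
\]
By \eqref{eq_P3} and \eqref{eq_int}, and because $f_j$ and $S$ are independent given $W_j$,
\[
\frac{\partial\Phi}{\partial p_j}=mE\langle1+\gamma yf_j(x),DT(S)\rangle=mE\langle g_1(W_j),F_1(W_j)\rangle .
\]
Applying \eqref{eq_stein} $K$ times gives
\begin{equation}\label{eq_expand}
\frac{\partial\Phi}{\partial p_j}=m\sum_{r=1}^Kp_j^{r-1}A_r(p)+\mathcal E_j,\qquad
\mathcal E_j=mp_j^KE\langle g_{K+1}(W_j),F_{K+1}(W_j)\rangle,
\end{equation}
where $A_r(p)=\langle Eg_r(W),ED^rT(S)\rangle$. The coefficients $A_r(p)$ do not depend on $j$.

\emph{Step 3: the remainder.} For fixed $u'\in\mathbb N_0^\Omega$, inequality~\eqref{eq_P2} applied to $T(B+u')$ gives
\[
n^r\|ED^rT(B+u')\|^2\leq r!/4 .
\]
The function $F_r(u)$ is an average of such expectations, so $\|F_r(u)\|^2\leq r!/(4n^r)$ for all $u$. If $p_j\leq s$, then \eqref{eq_gnorm} and \eqref{eq_ms} yield
\begin{align*}
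s|\mathcal E_j|&\leq ms^{K+1}\{8\gamma^2\varepsilon(3m)^K\}^{1/2}\Big\{\frac{(K+1)!}{4n^{K+1}}\Big\}^{1/2}\\
&=\Big\{\frac{k}{22}\,3^K(K+1)!\,s^{K+1}\Big\}^{1/2}\leq\{k(6Ks)^{K+1}\}^{1/2}.
\end{align*}
By \eqref{eq_s}, the last expression is at most $(32K^2)^{-(K+1)}\leq\tau_K/32$.

\emph{Step 4: cancellation.} Set $p(\tau)=(st_0(\tau),\ldots,st_K(\tau))$. Lemma~\ref{le_weights}(i) gives $\sum_jt_j^{r-1}t_j'=0$ for $r=1,\ldots,K$. Hence the terms involving $A_r$ in \eqref{eq_expand} cancel along this curve, and
\[
\frac{d}{d\tau}\Phi\{p(\tau)\}=\sum_{j=0}^Kst_j'(\tau)\mathcal E_j .
\]
By Step 3 and Lemma~\ref{le_weights}(iii),
\begin{equation}\label{eq_phi}
|\Phi\{p(\tau_K)\}-\Phi\{p(0)\}|\leq\tau_K/128 .
\end{equation}

It remains to return to a fixed sample size. Let $\mathcal A\subset\Omega^n$. If $S$ has fewer than $n$ points, put $T(S)=0$. Otherwise, let $T(S)$ be the probability that an ordered sample of $n$ points drawn from $S$ without replacement lies in $\mathcal A$. Then $\Phi\{p(\tau)\}=\pi_n\mathbb P_\tau(\mathcal A)$, where $\pi_n$ is the probability that a Poisson variable with mean $2n$ is at least $n$. Chebyshev's inequality gives $\pi_n\geq1-2n/(n+1)^2\geq1/2$. Thus \eqref{eq_phi} implies $|\mathbb P_{\tau_K}(\mathcal A)-\mathbb P_0(\mathcal A)|\leq\tau_K/64$.
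\end{proof}

\section{Proof of Theorem~\ref{th_lower}}\label{sp_B}

We use the following form of the method of two priors. Suppose that under both priors the target lies in one interval of length $\ell$, that its two prior means differ by at least $\Delta$, and that the two marginal laws of the data are within $\delta$ in total variation. Then the minimax absolute error is at least
\begin{equation}\label{eq_two}
(\Delta-\ell\delta)/2 .
\end{equation}
Indeed, projecting an estimator onto the interval does not increase its error under either prior. The means of the projected estimator differ by at most $\ell\delta$, and each is within the worst-case error of the corresponding mean of the target.

Let $\cG$ satisfy Assumption A, take $\gamma$ equal to the upper bound in \eqref{eq_gamma}, and let $\mu$ be given by Proposition~\ref{pr_main}. By \eqref{eq_value}, (A1) and Lemma~\ref{le_weights}(ii), the target lies in the interval $1/2-\gamma/4+[0,\gamma\varepsilon]$. Its mean is
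\[
\frac12-\frac\gamma4+\frac\gamma2\{1-t_0(\tau)\}E\rho(f_0,f_1),
\]
which changes by at least $\gamma\varepsilon\tau_K/8$ between $\tau=0$ and $\tau=\tau_K$. By \eqref{eq_two},
\[
V_n\geq\frac{\gamma\varepsilon\tau_K}{2}\Big(\frac18-\frac1{64}\Big)\geq\frac{\gamma\varepsilon\tau_K}{32}\geq\frac{\kappa_K\tau_K}{32}\min\bigg\{\varepsilon,\Big(\frac{\varepsilon k^{K/(K+1)}}n\Big)^{1/2}\bigg\}.
\]
Since $K^{5/2}\leq4^K$, we have $\kappa_K\tau_K/32\geq c_K$. Taking the supremum over $\cG$ proves the first assertion.

For the second, fix $f\in\cC$ and compare $\eta=0$ with $\eta=n^{-1/2}f/2$. The optimal risks differ by $n^{-1/2}/4$. The Kullback--Leibler divergence of the second sample from the first is at most $1/4$, so the total variation distance is at most $1/2$ by Pinsker's inequality. Now \eqref{eq_two} with $\ell=\Delta=n^{-1/2}/4$ gives $V_n\geq n^{-1/2}/16$. \qed

\section{Proofs of Theorem~\ref{th_equiv} and the Corollaries}\label{sp_C}

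\subsection{An Upper Bound by Chaining}

The upper bound is a standard chaining argument, which we include in the form needed. Put $\varepsilon_j=2^{-j}$. Let $\cN_0$ consist of one element of $\cC$. For $j\geq1$, let $\cN_j$ be any maximal subset of $\cC$ with pairwise distances at least $\varepsilon_j$. Every element of $\cC$ is within $\varepsilon_j$ of $\cN_j$. Assign to each $f\in\cN_j$ a parent $\pi f\in\cN_{j-1}$ with $\rho(f,\pi f)\leq2\varepsilon_j$. Distinct elements with the same parent have distances in $[\varepsilon_j,4\varepsilon_j]$, so
\begin{equation}\label{eq_net}
\log|\cN_j|\leq\sum_{i=1}^jH(\varepsilon_i).
\end{equation}

\begin{lemm}\label{le_chain}
Let $0<\beta\leq\alpha\leq1$, and suppose that $\varepsilon\{1+H(\varepsilon)\}\leq n\beta^2$ for all $\varepsilon\in[\alpha,1]$. Then
\[
\max(V_n,L_n)\leq C\{\alpha+\beta\log(e/\alpha)\}.
\]
\end{lemm}

\begin{proof}
Let $J\geq0$ be the largest index with $\varepsilon_J\geq\alpha$, so that $\varepsilon_J<2\alpha$. For $1\leq j\leq J$, \eqref{eq_net} gives $\log(2|\cN_j|)\leq2n\beta^2/\varepsilon_j$.

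Let $\xi(f)$ be the empirical risk of $f$ minus its risk. For $f\in\cN_j$, the increment $\xi(f)-\xi(\pi f)$ is a centered average of independent variables that are bounded by $1$ and have second moment at most $2\varepsilon_j$. Bernstein's maximal inequality \citep{Boucheron2013} gives
\[
E\max_{f\in\cN_j}|\xi(f)-\xi(\pi f)|\leq C\bigg[\Big\{\frac{\varepsilon_j\log(2|\cN_j|)}n\Big\}^{1/2}+\frac{\log(2|\cN_j|)}n\bigg]\leq C\beta,
\]
where we used $\beta\leq\varepsilon_j$. For the element of $\cN_0$, we have $E|\xi|\leq n^{-1/2}\leq\beta$. Summing over the levels gives $E\max_{\cN_J}|\xi|\leq C\beta\log(e/\alpha)$.

Also $R^*_\eta\leq\min_{\cN_J}R_\eta\leq R^*_\eta+2\alpha$. The empirical risk minimizer over $\cN_J$ and its empirical risk therefore attain the stated bounds for $L_n$ and $V_n$, respectively.
\end{proof}

\subsection{Proof of Theorem~\ref{th_equiv}}

\emph{Part (a).} The upper bounds are trivial if $2\psi_n>1$. Otherwise, take $\alpha=\beta=2\psi_n$. For $\varepsilon\geq\alpha$, the definition of $\psi_n$ gives $\varepsilon H(\varepsilon)\leq n\psi_n^2$ and $\varepsilon\leq1\leq n\psi_n^2$. Lemma~\ref{le_chain} then bounds $V_n$ and $L_n$ by $C\psi_n\log n$.

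For the lower bound, fix $\varepsilon$ and write $u=\min[\varepsilon,\{\varepsilon H(\varepsilon)/n\}^{1/2}]$. If $H(\varepsilon)<3$, then $u\leq(3/n)^{1/2}\leq28V_n$. If $H(\varepsilon)\geq3$, then Theorem~\ref{th_lower} gives
\[
V_n\geq c_Kn^{-1/(2K+2)}u .
\]
This is immediate when $H(\varepsilon)\leq n$. When $H(\varepsilon)>n$, it follows from
\[
\{\varepsilon H(\varepsilon)^{K/(K+1)}/n\}^{1/2}\geq\varepsilon n^{-1/(2K+2)} .
\]
Choose $K=\lceil(\log n/\log\log n)^{1/2}\rceil$. Then
\begin{equation}\label{eq_K}
\log(1/c_K)+\frac{\log n}{2K+2}\leq C(\log n\log\log n)^{1/2}.
\end{equation}
Taking the supremum over $\varepsilon$ and using $n^{-1/2}\leq16V_n$, we get $V_n\geq\psi_n/\Gamma_n$. The lower bound on $L_n+n^{-1/2}$ follows from \eqref{eq_split} and $\psi_{2n}\geq\psi_n/\sqrt2$, after enlarging the constant.

\emph{Part (b).} Since $n^{-1/2}/16\leq V_n<c_K\alpha$, we have $n\alpha^2\geq4$. Let $\varepsilon\in[\alpha,1]$. If $H(\varepsilon)\geq3$, then Theorem~\ref{th_lower} forces $\varepsilon H(\varepsilon)^{K/(K+1)}<n\alpha^2$. Consequently,
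\[
\varepsilon H(\varepsilon)\leq n\alpha^2(n\alpha^2/\varepsilon)^{1/K}\leq n^{1+1/K}\alpha^2 .
\]
If $H(\varepsilon)<3$, then $\varepsilon\{1+H(\varepsilon)\}\leq4\leq n\alpha^2$. In both cases, $\varepsilon\{1+H(\varepsilon)\}\leq2n^{1+1/K}\alpha^2$. Apply Lemma~\ref{le_chain} with sample size $n'$ and $\beta=\alpha/\log(e/\alpha)$. \qed

\subsection{Proof of Corollary~\ref{co_entropy}}

Since $H\leq\log M$, we have $\psi_n\leq n^{-1/\max(2,1+a)+o(1)}$. For the converse, choose $\cN_j$ of the largest possible cardinality $M(\varepsilon_j)$. By \eqref{eq_net}, some $i\leq j$ has $H(\varepsilon_i)\geq j^{-1}\log M(\varepsilon_j)$. As $\varepsilon_i\geq\varepsilon_j$,
\[
\psi_n\geq n^{-1/2}+\min\bigg[\varepsilon_j,\Big\{\frac{\varepsilon_j\log M(\varepsilon_j)}{jn}\Big\}^{1/2}\bigg].
\]
Take $\varepsilon_j$ of order $n^{-1/(1+a)}$ and apply Theorem~\ref{th_equiv}(a). \qed

\subsection{Proof of Corollary~\ref{co_det}}

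Let $T$ take values in $[0,1]$ and have error at most $e_*$ for all sign-valued regression functions. We show that its error is at most $e_*$ for every $\eta$. Both $R^*_\eta$ and the law of the sample are continuous in $\eta$ under the uniform norm, so we may assume that $\eta$ takes finitely many values.

By (B1), we can partition $\cX$ into finitely many cells of mass at most $\delta$ on which $\eta$ is constant. Let $g$ be constant on each cell, with independent random signs whose means are the values of $\eta$. Except on an event of probability at most $n^2\delta$, the covariates fall in distinct cells. The law of the sample from $g$, averaged over $g$, is therefore within $n^2\delta$ in total variation of its law under $\eta$. Hence
\[
E_\eta|T-R_\eta^*|\leq e_*+E|R_g^*-R_\eta^*|+n^2\delta .
\]
By (B2), the class has a $\zeta$-net of some finite size $M_\zeta$. For each $f$, Hoeffding's lemma shows that $\int(g-\eta)f\,dP$ is sub-Gaussian with variance proxy $\delta$. Thus
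\[
2E|R_g^*-R_\eta^*|\leq E\sup_{f\in\cC}\Big|\int(g-\eta)f\,dP\Big|\leq4\zeta+\{2\delta\log(2M_\zeta)\}^{1/2}.
\]
Let $\delta\to0$ and then $\zeta\to0$. \qed

\section{Proof of Theorem~\ref{th_prog}}\label{sp_D}

The upper bound is attained by $v(U)$. For the lower bound, let $P$ be uniform on $\{1,\ldots,d\}$ and identify $x\in\cF$ with the classifier $2x-1$. Then $\rho(x,x')=\|x-x'\|_1/d$. Let $H$ be the local entropy of this class, so that $H\leq d$, and put
\[
\ell_*=\max_{x\in\cF}\|x\|_1,\qquad\Lambda=\sup_{0<\varepsilon\leq1}\varepsilon dH(\varepsilon).
\]
We bound $V(\cF)$ from below, and $w(\cF)$ from above, in terms of these two quantities.

\emph{Step 1: a two-point bound.} For nonzero $x\in\cF$, compare $\theta=2x-1$ with $\theta+x/\|x\|_1^{1/2}$. Both are positive exactly on the support of $x$, so $x$ is optimal for both, and the values differ by $\|x\|_1^{1/2}$. The two parameters are at Euclidean distance $1$, so the laws of $U$ are within $1/2$ in total variation. By \eqref{eq_two},
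\begin{equation}\label{eq_ell}
V(\cF)\geq\ell_*^{1/2}/4 .
\end{equation}

\emph{Step 2: a Gaussian limit of Proposition~\ref{pr_main}.} Let $\cG$ satisfy Assumption A, fix $K$, and put $r=\varepsilon d$. For all large $n$, we may apply Proposition~\ref{pr_main} with
\[
\gamma_n=\kappa_K\{k^{K/(K+1)}/(n\varepsilon)\}^{1/2},
\]
obtaining a measure $\mu_n$ on $\cG$. Along a subsequence, $\mu_n$ converges to some $\mu$, and independent draws $x_0,x_1$ from $\mu$ satisfy $E\|x_0-x_1\|_1\geq r/4$.

Define $U_n(i)=(d/n)^{1/2}\sum_{l=1}^nY_l1\{X_l=i\}$ for $i=1,\ldots,d$. Given $f_j=2x_j-1$, $j=0,\ldots,K$, the vector $U_n$ has mean
\[
\theta_\tau=b\sum_{j=0}^Kt_j(\tau)f_j,\qquad b=\frac{\kappa_K}2\Big(\frac{k^{K/(K+1)}}r\Big)^{1/2},
\]
and its covariance tends to $I_d$. By the central limit theorem, the marginal law of $U_n$ converges weakly along the subsequence to that of $\theta_\tau+Z$, with the $f_j$ drawn independently from $\mu$. Total variation does not increase under taking a statistic, and it is lower semicontinuous under weak convergence. The marginal laws of $\theta_0+Z$ and $\theta_{\tau_K}+Z$ are therefore within $\tau_K/64$.

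\emph{Step 3: the optimal value.} The sign vector of $\theta_\tau$ is $f_0$, so $x_0$ is optimal. Since $f_j\cdot x_0=\|x_j\|_1-\|x_j-x_0\|_1$,
\[
v(\theta_\tau)=b\sum_{j=0}^Kt_j(\tau)\|x_j\|_1-b\sum_{j=1}^Kt_j(\tau)\|x_j-x_0\|_1 .
\]
By (A1), the first term lies in a fixed interval of length $4br$, and the term subtracted lies in $[0,2br]$. The mean of the first term does not depend on $\tau$. The mean of the second changes by at least $br\tau_K/4$ between $\tau=0$ and $\tau=\tau_K$. By \eqref{eq_two},
\[
V(\cF)\geq\frac{br\tau_K}2\Big(\frac14-\frac6{64}\Big)\geq\frac{br\tau_K}{16}\geq c_K\{rk^{K/(K+1)}\}^{1/2}.
\]
As $k\leq d$, it follows that whenever $H(\varepsilon)\geq3$,
\[
V(\cF)\geq c_Kd^{-1/(2K+2)}\{\varepsilon dH(\varepsilon)\}^{1/2}.
\]
If $0<H(\varepsilon)<3$, then two points of $\cF$ are at Hamming distance at least $\varepsilon d$, so $\varepsilon dH(\varepsilon)\leq6\ell_*$. Combining these bounds with \eqref{eq_ell}, and choosing $K$ as in \eqref{eq_K} with $d$ in place of $n$, we obtain
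\begin{equation}\label{eq_Vlow}
\ell_*^{1/2}+\Lambda^{1/2}\leq\Gamma_dV(\cF).
\end{equation}

\emph{Step 4: the Gaussian width.} Use the nets of Section~\ref{sp_C} up to level $J=\lceil\log_2d\rceil$, at which $\cN_J=\cF$. By \eqref{eq_net}, $\log|\cN_j|\leq2\Lambda/(\varepsilon_jd)$. For $x\in\cN_j$, the variable $Z\cdot(x-\pi x)$ is Gaussian with variance at most $2\varepsilon_jd$, so
\[
E\max_{x\in\cN_j}Z\cdot(x-\pi x)\leq(8\Lambda)^{1/2}.
\]
Let $\bar x$ be the element of $\cN_0$. Summing over the levels gives $E\max_{x\in\cF}Z\cdot(x-\bar x)\leq J(8\Lambda)^{1/2}$. This maximum is nonnegative and $Z$ is symmetric, so
\[
w(\cF)\leq\ell_*^{1/2}+2J(8\Lambda)^{1/2}.
\]
Together with \eqref{eq_Vlow}, this proves the theorem after enlarging the constant in $\Gamma_d$. \qed

\end{document}
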